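# A pole-free half-plane for the L-functions of genus two curves and regular symplectic motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Potential automorphy and Brauer's theorem continue an L-function meromorphically, but leave open whether its poles approach the edge of the critical strip. We show that they do not, for abelian surfaces without extra endomorphisms and for regular symplectic compatible systems, over any totally real field. The proof descends holomorphy through non-solvable extensions. It uses the faithful Artin induction theorem and the large sieve method of Lemke Oliver and Smith.

## 1. Introduction

Let $A$ be an abelian surface over a totally real field $K$, for example the Jacobian of a curve of genus two. The Euler product $L(A,s)$ converges absolutely for $\Re s>3/2$, and it is conjectured to be entire. The best previous results are as follows.

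* Boxer, Calegari, Gee and Pilloni [BCGP1] proved meromorphic continuation and the functional equation, by Taylor's method of potential automorphy [Ta]. Barnet-Lamb, Gee, Geraghty and Taylor [BLGGT] did the same for regular, odd, essentially self-dual compatible systems. These proofs write the L-function as a ratio of automorphic L-functions, "with no control over any possible poles" [BCGP1, §1.1]. Poles are excluded only where the denominators are known not to vanish, that is, in a classical region $\Re s>3/2-c/\log(2+|\Im s|)$ [IK, Ch. 5].
* $L(A,s)$ is entire when $A$ is modular. This is known for a positive proportion of abelian surfaces over $\mathbb Q$ [BCGP2].
* Zero-free half-planes have recently been obtained for finite-order Hecke L-functions [OAI, CT, Liu]. They give pole-free half-planes for Artin L-functions. They do not cover the higher-rank denominators above.

To my knowledge, it has been open whether $L(A,s)$ is holomorphic in any half-plane larger than $\Re s\ge 3/2$, even for $K=\mathbb Q$. We prove that it is.

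Write $s=\sigma+it$. A function has *polynomial growth* in an open half-plane if it is $O((2+|t|)^C)$ in each smaller closed half-plane, for some $C$. For $0<\delta_0\le 1/2$, let $Z(\delta_0)$ be the statement that no Dedekind zeta function of a totally real field vanishes in $\sigma>1-\delta_0$.

**Theorem 1.** *Let $K$ be totally real and let $A/K$ be an abelian surface with $\operatorname{End}(A_{\bar K})=\mathbb Z$. There is $\delta>0$ such that $L(A,s)$ is holomorphic and of polynomial growth in $\sigma>3/2-\delta$. If $Z(\delta_0)$ holds, one may take $\delta=\min(\delta_0/2,\,1/9)$.*

*The same holds for $L(E,s)$, where $E$ is a non-CM elliptic curve over a quadratic extension of $K$ that is not geometrically isogenous to its conjugate.*

**Theorem 2.** *Let $K$ be totally real and let $\mathcal R=\{r_\lambda\}$ be a weakly compatible system of $d$-dimensional representations of $G_K$, unramified outside $S$, in the sense of* [BLGGT]. *Suppose that each $r_\lambda$ is irreducible, has distinct Hodge–Tate numbers at each embedding, and is symplectic with multiplier $\epsilon^{-w}$. Here $\epsilon$ is the cyclotomic character and $w$ is odd. Fix a complex embedding of the coefficient field.*

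*There is $\delta>0$ such that $L^S(\mathcal R,s+w/2)$ is holomorphic and of polynomial growth in $\sigma>1-\delta$. If $Z(\delta_0)$ holds, one may take $\delta=\min(\delta_0/2,\,1/(2d+1))$.*

The existence of $\delta$ is unconditional and uses no zero-free half-plane. Truncated Perron summation then gives a power saving for the Dirichlet coefficients:
$$\sum_{k\le x}a_k(A)\ll_A x^{3/2-\delta'}\qquad\text{for some }\delta'>0.$$
In particular the Dirichlet series converges to the left of $\sigma=3/2$.

The preprints [CT] and [Liu] prove $Z(1/32)$ and $Z(1/8)$ respectively. With the latter, every L-function in Theorem 1 is holomorphic in the single half-plane $\sigma>23/16$. We do not prove that these functions are entire, and we do not reach the central point.

### The descent theorem

Let $K$ be any number field and $S$ a finite set of primes. For $\mathfrak p\notin S$, fix complex numbers $\alpha_{1,\mathfrak p},\dots,\alpha_{d,\mathfrak p}$ of modulus at most $1$. For a finite extension $F/K$, with absolute discriminant $D_F$, put
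$$L_F(s)=\prod_{\mathfrak p\notin S}L_{F,\mathfrak p}(s)=\sum_{k\ge1}\frac{a_F(k)}{k^s},\qquad L_{F,\mathfrak p}(s)=\prod_{\mathfrak P\mid\mathfrak p}\prod_{i=1}^d\Bigl(1-\frac{\alpha_{i,\mathfrak p}^{f(\mathfrak P/\mathfrak p)}}{N\mathfrak P^{s}}\Bigr)^{-1}.$$

For $0<\eta\le1$, an *$\eta$-family* is a set $\mathcal F$ of extensions of $K$, all of the same degree $n\ge2$, such that:

* each is primitive, meaning that it has no intermediate fields;
* their Galois closures are distinct;
* for all large $Q$, at least $Q^\eta$ of them have $D_F\le Q$.

**Theorem 3.** *Let $\mathcal F$ be an $\eta$-family. Suppose there are $\kappa,C>0$ such that every $L_F$ with $F\in\mathcal F$ is entire and satisfies*
$$|L_F(s)|\le C D_F^{\kappa}(2+|t|)^C\qquad(\sigma\ge0).\tag{1}$$
*Then $L_K$ continues holomorphically, with polynomial growth, to $\sigma>1-\delta$ for some $\delta>0$. If the fields in $\mathcal F$ are totally real and $Z(\delta_0)$ holds, one may take*
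$$\delta=\min\Bigl(\frac{\delta_0}2,\ \frac{\eta}{2\kappa+\eta}\Bigr).$$

The idea is as follows. The quotient $L_F/L_K$ is governed by the correlation between a fixed sequence on the primes and an Artin character of $F$. Lemke Oliver and Smith [LOS] showed how to bound such correlations for most $F$ without Artin's conjecture. So at each scale some $F$ has $L_F$ close to $L_K$, and cancellation passes from $L_F$ to $L_K$. The field $F$ changes with the scale.

Sections 2 and 3 prove Theorem 3. Section 4 shows that Moret-Bailly's theorem yields $\eta$-families for every $\eta<1/2$. Sections 5 and 6 prove automorphy over such families. Implied constants may depend on all fixed data, including $n$, but never on $Q$ or $F$.

## 2. Large values of Artin character sums

Put $m=[K:\mathbb Q]$. For large $Q$, let $\mathcal F(Q)$ consist of exactly $\lceil Q^\eta\rceil$ members of $\mathcal F$ with $D_F\le Q$.

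Let $\tilde F$ be the Galois closure of $F/K$. Let $\rho_F$ be the degree $n$ permutation character of $\operatorname{Gal}(\tilde F/K)$ minus the trivial character. For a character $\chi$ of this group, put $\chi(\mathfrak p)=\chi(\operatorname{Frob}_{\mathfrak p})$ at unramified primes and $\chi(\mathfrak p)=0$ otherwise.

Since $F$ is primitive, every nontrivial normal subgroup is transitive, and so has no fixed vector in $\rho_F$. Thus every irreducible constituent of $\rho_F$ is faithful. We use the following theorem, whose case $S_n$ goes back to [LOTZ].

**Faithful Artin induction** [LOS, Theorem 1.3]. *Every faithful irreducible character of a finite group is a rational linear combination of monomial characters all of whose irreducible constituents are faithful.*

**Lemma 4.** *Fix $u>0$ and $0<\gamma\le1/4$. Let $Q$ be large, $1\le H\le Q^u$, and $|b_{\mathfrak p}|\le1$. Let $\mathcal E$ be the set of $F\in\mathcal F(Q)$ with*
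$$\Bigl|\sum_{H<N\mathfrak p\le 2H}b_{\mathfrak p}\rho_F(\mathfrak p)\Bigr|>V:=H^{1-\gamma}(\log Q)^{2/3}.$$
*The following hold uniformly in $H$ and $(b_{\mathfrak p})$.*

*(a) $|\mathcal E|\ll Q^{3\gamma(c+u)}$, where $c$ depends only on $K$ and $n$.*

*(b) If the fields are totally real, $Z(\delta_0)$ holds, and $2\gamma\le\delta_0$, then $|\mathcal E|\ll Q^{2\gamma u}$.*

*Proof.* There are at most $2mH$ primes in the sum. Hence $\mathcal E$ is empty for bounded $H$, and we may assume that $H$ exceeds any fixed constant.

(a) We follow [LOS], where the use of high powers is credited to Friedlander and Iwaniec. Only finitely many groups occur. So faithful induction writes $\rho_F$ using boundedly many terms with bounded coefficients. For each $F\in\mathcal E$ we can therefore choose a monomial character $\phi_F$ with faithful constituents such that
$$\Bigl|\sum b_{\mathfrak p}\phi_F(\mathfrak p)\Bigr|\ge c_1V,$$
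where $c_1>0$ is constant. Let $f_F$ be the completely multiplicative function on ideals with $f_F(\mathfrak p)=\phi_F(\mathfrak p)$ if $N\mathfrak p>(2\,n!)^4$, and $f_F(\mathfrak p)=0$ otherwise.

Let $F\ne F'$. The constituents of $\phi_F$ and of $\phi_{F'}$ have different kernels in $G_K$, so $\phi_F\bar\phi_{F'}$ has no trivial constituent. By Mackey's formula it is a sum of monomial characters. Its Artin L-function is therefore a product of boundedly many nontrivial Hecke L-functions, of bounded degree and conductor $Q^{O(1)}$. In particular it is entire.

The series $\sum f_F\bar f_{F'}(\mathfrak a)N\mathfrak a^{-s}$ is this L-function times an Euler product holomorphic in $\sigma\ge3/4$. The factors of that product are $1+O(N\mathfrak p^{-3/2})$, except at $O(\log Q)$ primes, where they are $O(1)$. Mellin inversion and the convexity bound on $\sigma=3/4$ give, for $y\ge1$,
$$\sum_{\mathfrak a}f_F(\mathfrak a)\overline{f_{F'}(\mathfrak a)}\,e^{-N\mathfrak a/y}\ll y^{3/4}Q^{c_2},$$
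with $c_2$ depending only on $K$ and $n$. For $F=F'$ the sum is $O(y^{1+\gamma})$, by absolute convergence at $1+\gamma$.

Put $c=4(c_2+1)$. For $y\ge Q^c$, each absolute row sum of this Gram matrix is $O(y^{1+\gamma})$. Hence, for any coefficients $\beta_{\mathfrak a}$,
$$\sum_{F\in\mathcal E}\Bigl|\sum_{N\mathfrak a\le y}\beta_{\mathfrak a}f_F(\mathfrak a)\Bigr|^2\ll y^{1+\gamma}\sum|\beta_{\mathfrak a}|^2.$$

Let $\nu$ be the least integer with $H^\nu\ge Q^c$. Then $H^\nu\le Q^{c+u}$ and $\nu\ll\log Q$. Take $y=(2H)^\nu$ and
$$\beta_{\mathfrak a}=\sum_{\mathfrak p_1\cdots\mathfrak p_\nu=\mathfrak a}b_{\mathfrak p_1}\cdots b_{\mathfrak p_\nu},$$
where the primes have norm in $(H,2H]$. Then $|\beta_{\mathfrak a}|\le\nu^\nu$ and $\sum|\beta_{\mathfrak a}|\le(2mH)^\nu$, so
$$|\mathcal E|\,(c_1V)^{2\nu}\ll(2H)^{\nu(1+\gamma)}(2m\nu H)^\nu.$$
Thus $|\mathcal E|\ll H^{3\gamma\nu}\bigl(c_3\nu(\log Q)^{-4/3}\bigr)^\nu\le Q^{3\gamma(c+u)}$ for large $Q$.

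(b) Fix a smooth function $\psi\ge0$, supported in $[1/2,3]$, with $\psi\ge1$ on $[1,2]$. Let $r_E(\mathfrak p)$ count the primes of an extension $E$ having residue degree one over $\mathfrak p$.

For $F\ne F'$ we have $\langle\rho_F,\rho_{F'}\rangle=0$, so $F\otimes_KF'$ is a field $FF'$. For $E=K,F,F',FF'$, the explicit formula [IK, Ch. 5] and $Z(\delta_0)$ give
$$\sum_{\mathfrak p}r_E(\mathfrak p)\,\psi(N\mathfrak p/H)\log N\mathfrak p=H\int\psi+O(H^{1-\delta_0}\log Q).$$
The omitted prime ideals and prime powers contribute $O(H^{1/2})$, which is absorbed in the error.

At unramified primes, $\rho_F\rho_{F'}=r_{FF'}-r_F-r_{F'}+1$. The ramified primes contribute $O(\log Q)$. Therefore
$$\sum_{\mathfrak p}\rho_F(\mathfrak p)\rho_{F'}(\mathfrak p)\,\psi(N\mathfrak p/H)\log N\mathfrak p\ll H^{1-\delta_0}\log Q.$$
For $F=F'$ this sum is $O(H)$. Add the inequalities defining $\mathcal E$, with suitable unimodular coefficients, and apply Cauchy–Schwarz in $\mathfrak p$:
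$$|\mathcal E|^2V^2\ll|\mathcal E|H^2+|\mathcal E|^2H^{2-\delta_0}\log Q.$$
The last term is $o(|\mathcal E|^2V^2)$. Hence $|\mathcal E|\ll H^{2\gamma}$. ∎

## 3. Proof of Theorem 3

Call $(\gamma,u)$ *good* if there is $\varepsilon>0$ such that $|\mathcal E|\ll Q^{\eta-2\varepsilon}$ uniformly in Lemma 4. Fix a good pair, such an $\varepsilon$, and a number $\sigma_1\in(1-\gamma,1)$. Put $x=Q^u$ and
$$R_F(s)=\prod_{N\mathfrak p\le x,\ \mathfrak p\notin S}L_{F,\mathfrak p}(s)/L_{K,\mathfrak p}(s).$$
This finite product is holomorphic and nonzero in $\sigma>0$. Moreover $R_F^{\pm1}\ll1$ in $\sigma\ge2$.

**Lemma 5.** *For every large $Q$ there is $F\in\mathcal F(Q)$ such that $|R_F(s)|=Q^{o(1)}$, uniformly for $\sigma\ge\sigma_1$ and $|t|\le Q^\varepsilon$.*

*Proof.* We may assume $\sigma\le2$. Put $a_{\mathfrak p}=\sum_i\alpha_{i,\mathfrak p}$ for the primes in the product, and $a_{\mathfrak p}=0$ otherwise. Since $\sigma\ge3/4$ and only $O(\log Q)$ primes ramify,
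$$\log R_F(s)=\sum_{\mathfrak p}a_{\mathfrak p}\rho_F(\mathfrak p)N\mathfrak p^{-s}+O\bigl((\log Q)^{1/4}\bigr).$$
Apply Lemma 4 to each of the sequences
$$b_{\mathfrak p}=d^{-1}a_{\mathfrak p}N\mathfrak p^{-i\tau}\log^j(N\mathfrak p/H).$$
Here $H\le x$ runs over $1,2,4,\dots$, and $\tau,j$ are integers with $|\tau|\le Q^\varepsilon$ and $0\le j\le\log Q$. In total $O(Q^{\eta-\varepsilon}\log^2Q)$ fields are exceptional. Choose $F$ outside all the exceptional sets.

Write $s=i\tau+z$ with $|z|\le3$, and expand
$$N\mathfrak p^{-z}=H^{-z}\sum_{j\ge0}\frac{(-z)^j}{j!}\log^j(N\mathfrak p/H).$$
In the range $H<N\mathfrak p\le2H$, the terms with $j\le\log Q$ contribute $O(H^{1-\gamma-\sigma_1}(\log Q)^{2/3})$. The remaining terms contribute $O(Q^{-1})$. Summing over $H$ gives $\log R_F(s)\ll(\log Q)^{2/3}$. ∎

**Proposition 6.** *If $u=\kappa/\sigma_1$, then $L_K$ is holomorphic and of polynomial growth in $\sigma>\sigma_1$.*

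*Proof.* Put $g_j(z)=j!/\bigl(z(z+1)\cdots(z+j)\bigr)$ for $j\ge1$. If $D(s)=\sum a(k)k^{-s}$ converges absolutely in $\sigma>1$, then for $\sigma\ge0$
$$\sum_{k\le x}\frac{a(k)}{k^{s}}\Bigl(1-\frac kx\Bigr)^j=\frac1{2\pi i}\int_{(2)}D(s+z)\,x^zg_j(z)\,dz.\tag{2}$$
The series $L_F$ and $L_KR_F$ have the same coefficients up to $x$. So do $L_K$ and $L_F/R_F$.

Let $\theta_0$ be the infimum of the numbers $\theta\ge\sigma_1$ such that $L_K$ is holomorphic and of polynomial growth in $\sigma>\theta$. Then $\theta_0\le1$. Suppose that $\theta_0>\sigma_1$.

Fix $\theta>\theta_0$ and a small $\xi>0$. For large $Q$, take $F$ from Lemma 5 and put $T=Q^\varepsilon/2$. Below, $j$ is a sufficiently large integer independent of $Q$.

*Step 1: a bound for $L_F$ on $\sigma=\theta$.* We claim that
$$L_F(\theta+it)\ll Q^\xi(2+|t|)^{O(1)}.\tag{3}$$
For $|t|>T$ this follows from (1), since then $Q^\kappa\le(2|t|)^{\kappa/\varepsilon}$.

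Let $s=\theta+it$ with $|t|\le T$, and let $\Sigma$ be the left side of (2) for $D=L_F$. Move the contour to $\Re z=-\sigma_1$. Since $x^{-\sigma_1}Q^\kappa=1$, the bound (1) gives
$$\Sigma=L_F(s)+O\bigl((2+|t|)^C\bigr).$$
Now compute $\Sigma$ using $D=L_KR_F$. Move the part $|\Im z|\le T$ of the contour to $\Re z=\xi/2u$. By Lemma 5, the new vertical segment contributes at most $Q^{\xi/2+o(1)}(2+|t|)^{O(1)}$. The horizontal segments and the tails contribute $O(x^2QT^{O(1)-j})=O(1)$. This proves (3).

*Step 2: a bound for $L_F$ on $\sigma=\sigma_1$.* Apply the Phragmén–Lindelöf principle on $0\le\sigma\le\theta$, using (1) and (3):
$$L_F(\sigma_1+it)\ll Q^{\kappa(1-\sigma_1/\theta)+\xi}(2+|t|)^{O(1)}.$$

*Step 3: return to $L_K$.* Use (2) with $s=0$ and $D=L_F/R_F$. Move the part $|\Im z|\le T$ of the contour to $\Re z=\sigma_1$. The horizontal segments and the tails again contribute $O(1)$. Therefore
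$$S_j(x):=\sum_{k\le x}a_K(k)\Bigl(1-\frac kx\Bigr)^j\ll x^{\sigma_1}Q^{\kappa(1-\sigma_1/\theta)+2\xi}=x^{\theta'},$$
where
$$\theta'=\theta-\frac{(\theta-\sigma_1)^2}{\theta}+\frac{2\xi}{u}.$$
If $\theta$ is close enough to $\theta_0$ and $\xi$ is small enough, then $\theta'<\theta_0$.

The sum $S_j(x)$ does not involve $F$, and the bound holds for all large $x$. The identity
$$L_K(s)\,g_j(s)=\int_1^\infty S_j(x)\,x^{-s-1}dx\qquad(\sigma>1)$$
now continues $L_K$ holomorphically to $\sigma>\theta'$, with growth $O(|s|^{j+1})$ in smaller half-planes. This contradicts the definition of $\theta_0$. ∎

*Proof of Theorem 3.* Choose $\gamma\le1/4$ with $3\gamma(c+2\kappa)<\eta$. Put $\sigma_1=1-\gamma/2$ and $u=\kappa/\sigma_1\le2\kappa$. By Lemma 4(a) the pair $(\gamma,u)$ is good, and Proposition 6 gives the first assertion.

For the second, let $\gamma$ be the stated value of $\delta$. Take any $\sigma_1\in(1-\delta,1)$ and put $u=\kappa/\sigma_1$. Then
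$$2\gamma u<\frac{2\delta\kappa}{1-\delta}\le\eta,$$
so the pair is good by Lemma 4(b). Apply Proposition 6 and let $\sigma_1\to1-\delta$. ∎

We record how (1) will be verified.

**Lemma 7.** *Suppose that $L_F(s)=L^S(s,\Pi_F)$ for every $F\in\mathcal F$, where $\Pi_F$ is a unitary cuspidal representation of $\mathrm{GL}_d(\mathbb A_F)$ and $d\ge2$. Suppose that the archimedean parameters of the $\Pi_F$ lie in a fixed finite set, and that their conductors have bounded norm. Then (1) holds for every $\kappa>d/2$.*

*Proof.* By Godement–Jacquet, $L(s,\Pi_F)$ is entire of finite order and has a functional equation of conductor $O(D_F^d)$. For fixed small $\xi>0$ it is $O(1)$ on $\sigma\ge1+\xi$, and hence $O(D_F^{d(1/2+\xi)}(2+|t|)^{O(1)})$ on $\sigma=-\xi$. Apply Phragmén–Lindelöf. Removing the factors above $S$ multiplies the function by a Dirichlet polynomial that is uniformly bounded on $\sigma\ge0$. ∎

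In our applications, $\Pi_F$ corresponds to the restriction to $G_F$ of a fixed compatible system. The last two hypotheses then follow from local–global compatibility, because each $K_v$ has only finitely many extensions of degree at most $n$.

## 4. Counting Moret-Bailly fields

Let $X$ be a smooth, geometrically irreducible $K$-variety of positive dimension. Let $\Sigma$ be a finite set of places. For $v\in\Sigma$, let $\Omega_v\subset X(K_v)$ be nonempty and open.

Moret-Bailly's theorem ([MB]; see [BLGGT, Proposition 3.1.1]) gives a finite extension $F/K$ and a point $P\in X(F)$ with the following property:

$(*)$ Every $v\in\Sigma$ splits completely in $F$, and every $K$-embedding $F\to K_v$ sends $P$ into $\Omega_v$.

**Proposition 8.** *Let $Y\to X$ be a connected finite étale Galois cover, and let $0<\eta<1/2$. For arbitrarily large $n$ there is an $\eta$-family of extensions of degree $n$, with Galois group $S_n$, such that each member $F$ has a point $P\in X(F)$ that satisfies $(*)$ and has connected fibre in $Y$.*

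*Proof.* *Removing the cover.* Spread the cover out over a ring of $S$-integers, with smooth base. By the Chebotarev theorem for schemes [Se2, Ch. 9], each conjugacy class of $\Gamma=\operatorname{Gal}(Y/X)$ is the Frobenius class of a positive density of closed points. Closed points with non-prime residue field have density zero, as do those above finitely many primes.

So for each class we can add a new place $v$ to $\Sigma$, taking $\Omega_v$ to be the residue disc of a point with that Frobenius class. Now $(*)$ implies that the image of $G_F$ meets every class of $\Gamma$. By Jordan's lemma the image is $\Gamma$, so the fibre is connected. It remains to arrange $(*)$.

*Reduction to a curve.* The sets $\Omega_v$ are Zariski dense, so we may assume that $X$ is affine. Suppose $\dim X>1$. By Bertini's theorem, a general hyperplane section is smooth and geometrically irreducible. Meeting $\Omega_v$ transversally is a nonempty $v$-adically open condition on the hyperplane. By weak approximation and induction, we may assume that $X$ is a curve.

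Let $C$ be its smooth completion, of genus $g$. Fix a map $h:C\to\mathbb P^1$ of degree $e\ge1$.

*A linear system.* Apply Moret-Bailly's theorem repeatedly, each time deleting the points already found. This gives a reduced effective divisor $D_0$ over $K$, of arbitrarily large degree $n$, which for each $v\in\Sigma$ consists of $n$ points of $\Omega_v$. Take $n\ge\max(7,2g+1)$ so large that
$$\frac{n-g-2e}{2n+2g-2}>\eta.\tag{4}$$

Let $V=H^0(C,\mathcal O(D_0))$, of dimension $r=n-g+1$. Let $f_0\in V$ be a section with divisor $D_0$, and fix an $\mathcal O_K$-lattice $\Lambda\subset V$ containing $f_0$.

A section that is $v$-adically close to a nonzero multiple of $f_0$, in the projective sense, has $n$ distinct zeros in $\Omega_v$. So there are an integer $N$ and a small ball $U$ about $f_0$ in $V\otimes_{\mathbb Q}\mathbb R$ such that every
$$f\in(f_0+N\Lambda)\cap BU$$
has this property at all $v\in\Sigma$. For large real $B$ there are $\gg B^{mr}$ such $f$.

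The generic hyperplane section of $C$ has Galois group $S_n$ [ACGH, III §1]. By the quantitative Hilbert irreducibility theorem [Se1, §13.1], all but $o(B^{mr})$ of our $f$ vanish at a single closed point $P$ whose residue field $F$ has Galois group $S_n$. These pairs $(F,P)$ satisfy $(*)$.

*Discriminants.* Choose a principal ideal domain $R=\mathcal O_K[1/N']$ over which $C$ and $\mathcal O(D_0)$ extend smoothly, with module of sections $\Lambda\otimes R$. The universal divisor is finite flat of degree $n$ over $\mathbb P^{r-1}_R$. Its discriminant is a section of a line bundle, hence a homogeneous form $\Delta$. Restricting to a base-point-free pencil and applying Riemann–Hurwitz shows that $\deg\Delta=2n+2g-2$. After scaling by a unit of $R$, we may assume that $\Delta$ is integral on $\Lambda$.

The divisor of the primitive part of $f$ is the spectrum of an $R$-order in $F$, whose discriminant divides $\Delta(f)$. At primes dividing $N'$, the exponent of the discriminant of $F/K$ is bounded independently of $f$. Hence
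$$D_F\ll|N_{K/\mathbb Q}\Delta(f)|\ll B^{m(2n+2g-2)}.\tag{5}$$

*Multiplicities.* The norm of $f$ along $h$ is a binary form of degree $n$ whose coefficients are forms of degree $e$ in $f$. Its roots are the conjugates of $h(P)$. So the absolute multiplicative height satisfies $\mathrm{Ht}(h(P))^n\ll B^e$.

A number field of degree $D$ has $O_D(Z^{2D})$ elements of height at most $Z$, uniformly in the field [LM]. Thus a given $F$ arises from $O(B^{2em})$ points $P$. Each $P$ determines $f$ up to $K^\times$, and a $K$-line contains $O(B^m)$ of our lattice points.

We therefore obtain $\gg B^{m(n-g-2e)}$ non-isomorphic extensions. They are primitive, and their Galois closures are distinct because $n\ge7$. Together with (4) and (5), this proves the proposition. ∎

Such a field $F$ is linearly disjoint from every Galois extension $M/K$ not having $A_n$ as a composition factor. Indeed $F\cap M$ is $K$ or $F$, and in the second case $\tilde F\subset M$.

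## 5. Proof of Theorem 1

In the elliptic curve case, let $A$ be the Weil restriction of $E$ to $K$. In both cases $A$ is "challenging" in the terminology of [BCGP1, §9.2]. We adapt the change of prime used there, so that it requires a point on just one fixed variety.

### Quoted results

Call an abelian surface *$\ell$-distinguished* if, at every place above $\ell$, it has good ordinary reduction and its two unit Frobenius eigenvalues are distinct modulo $\ell$.

*Modular* means attached to an automorphic representation of $\mathrm{GSp}_4$ of parallel weight two and central character $|\cdot|^2$. If the Tate module is absolutely irreducible, the transfer to $\mathrm{GL}_4$ is cuspidal and has the L-function and conductor of the surface.

*Vast and tidy* are the large-image conditions of [BCGP1, §7.5]. They are preserved by any base change linearly disjoint from the field generated by the $\ell$-torsion and $\mu_{\ell^\infty}$.

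In the following statements, $F$, $F'$ and $F_2$ are totally real.

**(B1)** [BCGP1, Lemma 9.2.5] There is a prime $p>2$, completely split in $K$, such that $A$ is $p$-distinguished, $A$ has a polarization of degree prime to $p$, and $\bar\rho_{A,p}$ is vast and tidy.

**(B2)** [BCGP1, Theorem 1.1.7] Let $\ell>2$ split completely in $F$. Let $B/F$ be $\ell$-distinguished, with a polarization of degree prime to $\ell$. If $\bar\rho_{B,\ell}$ is vast, tidy and ordinarily modular, then $B$ is modular. Ordinary modularity holds in particular if $\bar\rho_{B,\ell}\cong\bar\rho_{B',\ell}$ for a modular surface $B'$ with good ordinary reduction above $\ell$.

**(B3)** [BCGP1, Lemma 7.5.22] Let $F_2/F$ be quadratic, with $\ell>5$ unramified in $F_2$. Suppose that $B[\ell]$ is induced from a nondegenerate $G_{F_2}$-stable plane $W$ with conjugate $W^\perp$. If $G_{F_2(\mu_\ell)}$ has image $\mathrm{SL}(W)\times\mathrm{SL}(W^\perp)$, then $\bar\rho_{B,\ell}$ is vast and tidy.

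**(B4)** [BCGP1, Lemma 8.3.2] Let $F'/F$ be solvable. If $B/F$ is $\ell$-distinguished with $\bar\rho_{B,\ell}$ vast and tidy, and (B2) applies to $B_{F'}$, then $B$ is modular over $F$.

**(B5)** An elliptic curve over $F_2$ whose mod $5$ image contains $\mathrm{SL}_2(\mathbb F_5)$ is modular [FLS, Theorem 3]. If $F_2/F$ is quadratic and the Weil restriction has absolutely irreducible Tate module, then the Weil restriction is modular. This follows from automorphic induction and [BCGP1, Theorem 2.9.3].

We also use [CHT, Lemma 4.1.2]: there is a solvable Galois extension of $K$ with prescribed Galois completions at finitely many places, linearly disjoint from any given finite extension.

### Auxiliary choices

Take $p$ from (B1), and let $(d_1,d_2)$ be the type of the polarization. For $v\mid p$, the Frobenius polynomial $\chi_v$ of $A$ has four distinct roots $\alpha,\ p/\alpha,\ \beta,\ p/\beta$.

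Let $E_1:y^2=x^3-x$ and $E_2:y^2=x^3+1$. Choose a prime $q>16$ dividing neither $pd_1d_2$ nor any $\operatorname{disc}\chi_v$. We require $q$ to split completely in $K(A[p])$, in the splitting fields of the $\chi_v$, and in
$$\mathbb Q\bigl(i,\sqrt{-3},\sqrt{d_1},\sqrt{d_2},E_1[p],E_2[p]\bigr).$$

Let $\Sigma$ be the set of places above $p$, $q$ and $\infty$. Choose a quadratic extension $K_1/K$ split at $\Sigma$. Choose a solvable Galois extension $K'/K$, linearly disjoint from $K_1$ and split above $q$ and $\infty$, such that $A[q]$ and $E_1[q]$ become trivial over its completions above $p$. Put $K_2=K_1K'$.

### The variety

Let $X_0/K$ classify triples $(B,\iota,W)$, where:

* $B$ is an abelian surface with a polarization of type $(d_1,d_2)$;
* $\iota:A[p]\to B[p]$ is a symplectic isomorphism;
* $W\subset B[q]$ is a nondegenerate plane, defined after base change to $K_1$, whose conjugate is $W^\perp$.

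Since $p\ge3$, this is a smooth fine moduli space. The group $\mathrm{Sp}_4(\mathbb F_q)$ is transitive on nondegenerate planes. So, over $\bar K$, the space $X_0$ is the quotient by $\mathrm{SL}_2(\mathbb F_q)^2$ of the connected moduli space with symplectic level $pq$ structure.

Over $(X_0)_{K_2}$, form the twist of the modular curve $Y(q)$ that classifies elliptic curves $\mathcal E$ with a symplectic isomorphism $\mathcal E[q]\cong W$. Let $X$ be its Weil restriction along $(X_0)_{K_2}\to X_0$. The map $X\to X_0$ is smooth, and its geometric fibres are products of connected modular curves. Thus $X$ is smooth and geometrically irreducible.

The geometric monodromy group of $B[q]$ on $X$ is $\mathrm{SL}(W)\times\mathrm{SL}(W^\perp)$. That of $\mathcal E[5]$ on $X_{K_2}$ is $\mathrm{SL}_2(\mathbb F_5)$. Let $Y\to X$ be a connected Galois cover that dominates $X_{K_2}$ and trivializes both local systems.

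### Local points

Each $v\in\Sigma$ splits in $K_1$. So over $K_v$ the datum $W$ is a Galois-stable orthogonal decomposition $B[q]=W_1\oplus W_2$.

*Places above $q$ and $\infty$.* Take $B=E_1\times E_2$, with the principal polarization of $E_i$ multiplied by $d_i$, and take $W_i=E_i[q]$. Since $d_i$ is a square modulo $q$, the curves $E_i$ supply $\mathcal E$.

Above $q$, the isomorphism $\iota$ exists because both modules are trivial. At a real place it exists because, in both modules, the eigenspaces of complex conjugation are complementary Lagrangians.

Both $E_i$ are ordinary at $q$. Their Frobenius traces are distinct, since their Frobenius elements generate different fields. The traces differ by at most $4\sqrt q<q$. Hence $B$ is $q$-distinguished.

*Places above $p$.* Take $B=A$. Let $W_1$ be spanned by the Frobenius eigenlines for $\alpha$ and $p/\alpha$ modulo $q$, and let $W_2$ be spanned by the other two. These planes are orthogonal and nondegenerate. Over the completions of $K'$, the modules $W_1$, $W_2$ and $E_1[q]$ are all trivial, so $E_1$ supplies $\mathcal E$.

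Reduction is locally constant near a point of good reduction. We may therefore choose neighbourhoods $\Omega_v$ of these points on which $B$ remains distinguished above $p$ and $q$, and $\mathcal E$ retains good ordinary reduction above $q$.

### Modularity

Fix $\eta<1/2$ and apply Proposition 8 with $n$ large. Each field $F$ in the family is totally real, split at $p$ and $q$, and linearly disjoint from $K_2(A[p],\mu_{p^\infty})$. Its point gives a surface $B/F$ and a curve $\mathcal E/FK_2$.

The fibre of $Y$ is connected, so the Galois images on $B[q]$ and $\mathcal E[5]$ contain the geometric monodromy groups. Those groups are perfect, so the containments persist over solvable extensions.

By (B3), $\bar\rho_{B,q}$ is vast and tidy over both $F$ and $FK'$. The surface $\operatorname{Res}_{FK_2/FK'}\mathcal E$ has $q$-torsion $\operatorname{Ind}W\cong B[q]$. It is modular by (B5), and it has good ordinary reduction above $q$. So (B2) applies to $B_{FK'}$ with $\ell=q$, and (B4) shows that $B$ is modular over $F$.

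Finally, $A[p]\cong B[p]$ over $F$, and $B$ has good ordinary reduction above $p$. By (B2) with $\ell=p$, the surface $A_F$ is modular.

Take $L_F(s)=L^S(A_F,s+1/2)$, where $S$ is the set of bad primes of $A$. The parameters have modulus one by Weil's theorem. Lemma 7 gives (1) for every $\kappa>2$, so Theorem 3 applies. As $\eta\to1/2$ and $\kappa\to2$, we have $\eta/(2\kappa+\eta)\to1/9$. The omitted Euler factors of $L(A,s)$ are holomorphic and bounded in $\sigma\ge1$. ∎

## 6. Proof of Theorem 2

After a Tate twist we may assume $w=d-1$. The system is pure [BLGGT, §5.4], so its normalized parameters have modulus one.

### Quoted results

**(R1)** [BLGGT, Theorem 4.2.1] Let $L$ be an imaginary CM field, and let $\ell\ge2(d+1)$ with $\mu_\ell\not\subset L$. Let $r$ be the restriction to $G_L$ of a symplectic $\ell$-adic representation of $G_{L^+}$ with multiplier $\epsilon^{1-d}$. Suppose that:

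* $r$ is unramified almost everywhere, regular, and potentially diagonalizable above $\ell$;
* $\bar r|_{G_{L(\mu_\ell)}}$ is absolutely irreducible;
* $\bar r$ has an automorphic lift of the same kind that is crystalline and ordinary above $\ell$.

Then $r$ is automorphic.

Crystalline ordinary representations and Fontaine–Laffaille representations are potentially diagonalizable, and this property survives restriction [BLGGT, §1.4]. Automorphy passes up and down solvable extensions of CM or totally real fields, provided the representation remains irreducible [BLGGT, Lemma 2.2.2].

**(R2)** [HSBT, §1] The Dwork family
$$x_0^{d+1}+\dots+x_d^{d+1}=(d+1)\,z\,x_0\cdots x_d$$
gives a compatible system $V_\ell$ of rank $d$ on $T_0=\mathbb A^1\smallsetminus\mu_{d+1}$. It is symplectic with multiplier $\epsilon^{1-d}$ and has Hodge–Tate numbers $0,\dots,d-1$. If all prime factors of $N$ are large, its geometric monodromy modulo $N$ is $\mathrm{Sp}_d(\mathbb Z/N)$.

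For $\ell\equiv1\pmod{d+1}$, the Fermat fibre is ordinary in characteristic $\ell$, by Stickelberger's theorem. Hence $V_{\ell,z}$ is crystalline and ordinary at each place above $\ell$ where $z$ reduces to $0$.

**(R3)** [NT] All symmetric powers of a modular non-CM elliptic curve over a totally real field are cuspidal automorphic.

### The argument

By [BLGGT, Proposition 5.3.2], $\bar r_\lambda|_{G_{K(\mu_\ell)}}$ is absolutely irreducible for all $\lambda$ above a density one set of primes $\ell$. Choose a large such $\ell\equiv1\pmod{d+1}$ that splits completely in $K$ and in the coefficient field. Put $r=r_\lambda$ for some $\lambda\mid\ell$. Up to twist, $r$ is Fontaine–Laffaille above $\ell$. The representation $\bar r$ and its pairing are defined over $\mathbb F_\ell$.

Choose another large prime $\ell'\equiv1\pmod{d+1}$. By Hilbert irreducibility with weak approximation, choose an elliptic curve $E/K$ with good ordinary reduction above $\ell'$, whose images modulo $5$ and modulo $\ell'$ contain $\mathrm{SL}_2$. Put
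$$\bar r'=\operatorname{Sym}^{d-1}H^1(E_{\bar K},\mathbb F_{\ell'}).$$
Let $M/K$ be the field cut out by $\bar r$, $E[5\ell']$ and $\mu_\ell$.

Let $T\to (T_0)_K$ classify symplectic isomorphisms $V[\ell]\cong\bar r$ and $V[\ell']\cong\bar r'$. By (R2), the curve $T$ is geometrically irreducible. It has points at every real place, because involutions of multiplier $-1$ are symplectically conjugate.

Choose a totally real solvable extension $K'/K$, linearly disjoint from $M$, such that $T$ has a point above $z=0$ over each completion of $K'$ above $\ell\ell'$. Put $X=\operatorname{Res}_{K'/K}T_{K'}$. At real places take $\Omega_v=X(K_v)$. For $v\mid\ell\ell'$, let $\Omega_v$ be the set on which $z$ reduces to $0$ at every place above $v$. Also fix a totally imaginary quadratic extension $K''/K$ linearly disjoint from $K'M$.

Apply Proposition 8 with $Y=X$ and $n$ large. Each field $F$ in the family is totally real, and its point gives $z\in FK'$. The CM field $L=FK'K''$ is linearly disjoint from $M$ over $K$, so the residual images are unchanged over $L$.

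By (B5), (R3) and solvable base change, $\operatorname{Sym}^{d-1}H^1(E)$ is automorphic over $L$. By (R1) at $\ell'$, the representation $V_{\ell',z}$ is automorphic over $L$. By compatibility, so is $V_{\ell,z}$. By (R1) at $\ell$, the representation $r|_{G_L}$ is automorphic. Solvable descent then shows that $r|_{G_F}$ is cuspidal automorphic.

Lemma 7 and Theorem 3 now apply for every $\eta<1/2$ and $\kappa>d/2$. In the limit, $\eta/(2\kappa+\eta)\to1/(2d+1)$. ∎
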